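\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\En}{\mathcal E}
\newcommand{\Bd}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{\Large\bf Linear Sobolev extension at the endpoint $p=1$ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the linear Sobolev extension problem for $p=1$: if $m\ge n\ge2$, then every finite subset of $\R^n$ has a linear extension operator for $L^{m,1}(\R^n)$ whose norm is bounded in terms of $m$ and $n$. As a consequence, every subset of $\R^n$ has a bounded linear extension operator for $BV^m(\R^n)$.
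\end{abstract}

\section{Introduction}

The extension of smooth functions from arbitrary sets has been studied since the work of Whitney \cite{Wh}. Linear extension operators for $C^m(\R^n)$ were constructed by Fefferman \cite{F07}. The Sobolev version of the question concerns the space $L^{m,p}(\R^n)$ of functions with $\nabla^mF\in L^p(\R^n)$. These functions are continuous if $mp>n$, and also if $p=1$ and $m=n$. For a function $f$ on a finite set $E\subset\R^n$ one then puts
$$\|f\|_{L^{m,p}(E)}=\inf\{\|\nabla^mF\|_{L^p}:F\in L^{m,p}(\R^n),\ F|_E=f\}.$$
The \emph{Sobolev extension problem} asks whether this infimum is attained, up to a factor independent of $E$, by an extension that depends linearly on $f$; see \cite{CI}.

For $p>n$ the answer is positive. This is due to Shvartsman \cite{Sh} for $m=1$, to Israel \cite{Is} for $m=n=2$, and to Fefferman, Israel and Luli \cite{FIL} in general. Below the dimension, the work has centered on the case $m=n=2$, $1<p<2$. Carruth and Israel \cite{CI} related it to an extension problem on weighted trees, which Fefferman and Klartag \cite{FK} had solved for radially symmetric binary trees. The tree problem for $1<p<\infty$ has recently been solved by Yang, Yuan and Zhao \cite{YYZ} and by Jiang and Luli \cite{JL}, and \cite{YYZ} deduces the planar case from it.

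All of these Sobolev results require $p>1$, and there are reasons to doubt a positive answer for $p=1$. The trace space of $W^{1,1}$ on a hyperplane is $L^1$ by Gagliardo \cite{Ga}, and Peetre \cite{Pe} showed that it has no bounded linear extension operator. For other first order results with $p=1$ we refer to \cite{KRZ,Ty}. In $L^{m,1}(\R^n)$, the derivatives of order $j$ are in the same borderline situation on sets of dimension $n-m+j$. A finite set can imitate all the dimensions $0,1,\dots,n-1$ at different places and scales. Our first result shows that the answer is nevertheless positive.

\begin{thm}\label{main}
Let $m\ge n\ge2$ and let $E\subset\R^n$ be finite. There is a linear operator $T:\R^E\to L^{m,1}(\R^n)$ such that
$$Tf|_E=f\quad\text{and}\quad\|\nabla^mTf\|_{L^1}\le C(m,n)\|f\|_{L^{m,1}(E)}.$$
The same holds for the inhomogeneous space $W^{m,1}(\R^n)$ and its trace norm.
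\end{thm}

The condition $m\ge n$ is exactly what is needed for point values to make sense. To pass to infinite sets we use the space $BV^m(\R^n)$ of functions in $W^{m-1,1}(\R^n)$ whose derivatives of order $m$ are finite measures. These functions are continuous when $m\ge n\ge2$; see \cite{PV}.

\begin{thm}\label{bv}
Let $m\ge n\ge2$ and let $E\subset\R^n$ be arbitrary. There is a linear extension operator from $BV^m(\R^n)|_E$, with the quotient norm, to $BV^m(\R^n)$, of norm at most $C(m,n)$.
\end{thm}

We do not claim that this operator maps traces of $W^{m,1}$-functions into $W^{m,1}$. Both theorems rest on a result about trees whose vertices carry spaces of jets instead of numbers. The terms are explained in Section \ref{s-tree}.

\begin{thm}\label{tree}
Every $K$-graded system of dimension at most $D$ on a finite tree is $M$-solvable, with $M$ depending only on $m$, $D$ and $K$.
\end{thm}

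The weights and the branching of the tree are arbitrary here. The proof is an induction on $D$ in which each step uses a bounded number of layers. In this respect it resembles Fefferman's induction on jets \cite{F05} and Simon's factorization forests \cite{Si}. A single layer may contain any number of scales, as in the nonlinear constructions of \cite{Ga,Ty}. The layers are chosen at random, and averaging produces the linear operator.

The passage from $\R^n$ to trees meets a second difficulty that is specific to $p=1$. The measure $|\nabla^mF|\,dx$ may concentrate near a hyperplane, and so Poincar\'e inequalities cannot be summed over nested cubes. We replace them by estimates along segments with bounded overlap.

Section \ref{s-pre} introduces graded systems and contains the geometric estimates for Whitney cubes. Section \ref{s-proofs} proves the three theorems in the order stated. The proof of Theorem \ref{tree} uses only Section \ref{s-tree}.

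We write $a\lesssim b$ if $a\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. Constants may depend on $m$, $n$ and on parameters fixed earlier, but never on the set $E$, the tree or the functions involved.

\section{Preliminaries}\label{s-pre}

\subsection{Graded systems on trees}\label{s-tree}

Let $q$ be a seminorm on a space $V$ of dimension at most $D$. By Auerbach's lemma there are at most $D$ vectors $v_i$ and functionals $\xi_i$ with
\begin{equation}\label{auer}
q(v_i)=1,\qquad|\xi_i|\le q,\qquad q\Big(v-\sum_i\xi_i(v)v_i\Big)=0\quad(v\in V).
\end{equation}

\begin{lem}\label{hb}
Let $h$ be a seminorm on a vector space $X$. A linear map $\Psi$ from a subspace of $X$ to $V$ with $q\circ\Psi\le h$ has a linear extension to $X$ with $q\circ\Psi\le Dh$.
\end{lem}
\begin{proof}
Extend each $\xi_i\circ\Psi$ by the Hahn--Banach theorem. The remaining part of $\Psi$ takes values in the kernel of $q$ and can be extended arbitrarily.
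\end{proof}

Consider a finite rooted tree. A vertex $w$ other than the root is identified with the edge that joins it to its parent $w^-$. We write $u\ge w$ if $u$ is $w$ or a descendant of $w$, and $|w|$ for the depth of $w$. Paths always run away from the root.

\begin{defn}
A \emph{system of dimension at most $D$} assigns to each vertex $v$ a normed space $(V_v,|\cdot|)$ with $\dim V_v\le D$, where $V_v=0$ at the root and at the leaves. It assigns to each edge $w$ a weight $\beta_w>0$, a linear map $L_w:V_{w^-}\to V_w$ and a seminorm $N_w$ on $V_{w^-}$.

A \emph{datum} is a family $z=(z_w)$ of pairs $z_w=(P,P')\in V_{w^-}\times V_w$. We put
$$e_w(z)=\beta_w|P'-L_wP|+N_w(P),\qquad\|z\|=\sum_we_w(z).$$
A \emph{section} is a family $y=(y_v)$ with $y_v\in V_v$, regarded as the datum $(y_{w^-},y_w)$. The system is \emph{$M$-solvable} if there is a linear projection $S$ from the data onto the sections with $\|Sz\|\le M\|z\|$.
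\end{defn}

\begin{defn}
Let $K\ge1$. A system is \emph{$K$-graded} if the norm of each $V_v$ is the maximum of seminorms $p^0,\dots,p^{m-1}$, and there are numbers $\epsilon_w\ge0$, with sum at most $K$ along every path, such that
\begin{align}
p^j(L_wP)&\le2^{-j}(1+\epsilon_w)p^j(P)+KN_w(P)/\beta_w,\label{G1}\\
p^j(L_wP)&\ge2^{-j}p^j(P)-Kp^{>j}(P)-\epsilon_w|P|-KN_w(P)/\beta_w\label{G2}
\end{align}
for all $j$, all edges $w$ that are not leaves, and all $P\in V_{w^-}$. Here $p^{>j}=\max_{i>j}p^i$ and $p^{>m-1}=0$.
\end{defn}

The model for $p^j(P)$ is $\ell^j\sup|\nabla^jP|$, for a polynomial $P$ on a cube of side $\ell$.

\subsection{Whitney cubes and controlled families}

Fix $m\ge n\ge2$ and a finite nonempty set $E\subset\R^n$. Let $Y=\{F\in L^{m,1}(\R^n):F|_E=0\}$. Let $\PP_k$ be the space of polynomials of degree at most $k$, with $\PP_{-1}=0$ and $\PP=\PP_{m-1}$. For a ball or cube $\Omega$, let $P_\Omega F\in\PP$ be the mean over $x\in\Omega$ of the Taylor polynomial of $F$ at $x$. If $\Omega'\subset\Omega$ are balls or cubes with diameters comparable to $r$, then
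\begin{equation}\label{sob}
\sup_\Omega|F-P_{\Omega'}F|\lesssim r^{m-n}\int_\Omega|\nabla^mF|.
\end{equation}
Indeed, Taylor's formula bounds the error at $x$ by $C\int_\Omega|x-z|^{m-n}|\nabla^mF(z)|\,dz$.

Let $\W$ be a Whitney decomposition of $\R^n\setminus E$ into closed dyadic cubes with $\diam W\le\dist(W,E)\le4\diam W$; see \cite[Chapter VI]{St}. The cube $W$ has center $x_W$ and side $\ell(W)$. The sides of touching cubes differ by a factor of at most $4$. A cube that does not touch $W$ has distance at least $\ell(W)/4$ from it. The cubes $W^*=\frac98W$ have bounded overlap. A \emph{chain} is a sequence of Whitney cubes in which consecutive members touch. We abbreviate $P_W=P_WF$ and put
$$\|P\|_W=\ell(W)^{n-m}\sup_W|P|.$$
For cubes $A\subset CW$ and $P\in\PP$ we have
\begin{equation}\label{poly}
\ell(W)^{1-n}\|P\|_W\lesssim\ell(A)^{1-n}\|P\|_A.
\end{equation}

\begin{defn}
A countable family of quantities $q_i(F)\ge0$ is \emph{controlled} if there are functions $\omega_i\ge0$ with $\sum_i\omega_i\lesssim1$ such that $q_i(F)\le\int\omega_i|\nabla^mF|$ for all $i$ and all $F\in L^{m,1}(\R^n)$. It is \emph{controlled on $Y$} if this holds for $F\in Y$. A collection $\Z\subset\W$ is \emph{pinned} if the family $\|P_W\|_W$, $W\in\Z$, is controlled on $Y$.
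\end{defn}

If $(q_i)$ is controlled, $t_{ki}\ge0$ and $\sup_i\sum_kt_{ki}\lesssim1$, then the family $\sum_it_{ki}q_i$ is controlled. The same is true on $Y$. For touching cubes, \eqref{sob} gives
\begin{equation}\label{touch}
\|P_W-P_{W'}\|_W\lesssim\int_{W^*\cup W'^*}|\nabla^mF|.
\end{equation}
Hence the differences $\|P_W-P_{W'}\|_W$, over all pairs joined by a chain of bounded length, are controlled.

Let $d\Lambda$ be the usual measure on oriented lines: we integrate over directions $\theta$ and over translations in $\theta^\perp$. Almost every line misses $E$. The lines that meet a ball of radius $r$ have measure $Cr^{n-1}$. Put
$$g=\sum_{W\in\W}\chi_W\,\ell(W)^{-n}\sum_{W'\cap W\ne\emptyset}\int_{W'^*}|\nabla^mF|.$$

\begin{lem}\label{lines}
{\rm(i)} If a segment $I$ of length $\approx\ell(W)$ misses $E$ and meets $W,W'\in\W$, then $\ell(W)^{1-n}\|P_W-P_{W'}\|_W\lesssim\int_Ig\,ds$.

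{\rm(ii)} Let $I_i(\Lambda)\subset\Lambda$ be segments, possibly empty, which are independent of $F$ and whose interiors have bounded overlap on almost every line. Then the family $\int\int_{I_i(\Lambda)}g\,ds\,d\Lambda$ is controlled.
\end{lem}
\begin{proof}
The cubes $A$ that meet $I$ lie in $CW$ and contain a chain from $W$ to $W'$. By \eqref{poly} and \eqref{touch}, the left side in (i) is at most $C\sum_A\ell(A)^{1-n}\int_{A^*}|\nabla^mF|$. The set $I\cap A^*$ has length $\gtrsim\ell(A)$, and on it $g\gtrsim\ell(A)^{-n}\int_{A^*}|\nabla^mF|$. This proves (i).

By Fubini's theorem, the integrals in (ii) equal $\int\omega_ig$ with $\sum\omega_i\lesssim1$. It remains to insert the definition of $g$.
\end{proof}

\subsection{Pinned and linked cubes}

The following proposition contains all the geometry that we need. Part (d) will give the lower bound \eqref{G2}.

\begin{prop}\label{geo}
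There are $C_1\le C_2$, depending only on $m$ and $n$, with the following property. For each $H\ge C_2$ there are a collection $\Z\subset\W$ and a symmetric relation on $\W$, called being \emph{linked}, such that, with constants depending on $m$, $n$ and $H$:
\begin{enumerate}
\item[\rm(a)] $\Z$ is pinned.
\item[\rm(b)] Cubes joined by a chain of length at most $H$ are linked. Linked cubes satisfy $W'\subset CW$, and the differences $\|P_W-P_{W'}\|_W$ over all linked pairs are controlled.
\item[\rm(c)] Each $W\notin\Z$ is linked to a cube $W^+\subset C_1W$ with $\ell(W^+)\ge2\ell(W)$.
\item[\rm(d)] Let $a\in E$ and $r>0$. Let $W,W'\notin\Z$ lie in $B(a,Hr)$ and have sides at least $r$. Then $W$ is linked to $W'$, or to a cube $W''\subset B(a,C_2r)$ with $\ell(W'')\ge r$.
\end{enumerate}
\end{prop}

Let $\rho\ge10\sqrt n$ be a parameter, to be chosen in terms of $H$. Call a cube $W$ of side $\ell$ \emph{exposed} if there is a unit vector $\nu_W$ for which the open ball
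$$B_W=B(x_W+\rho\ell\nu_W,\rho\ell)$$
misses $E$. Otherwise call $W$ \emph{enclosed}. For exposed $W$, let $W^+$ be a Whitney cube containing $x_W+10\sqrt n\,\ell\nu_W$. Then $\ell(W^+)\ge2\ell$, $W^+\subset C_0W$, and a chain of length at most $C_0$ joins $W$ to $W^+$. Here $C_0$ depends only on $n$.

A closed ball is \emph{free} if its interior misses $E$. Let $E_W$ be the set of points of $E$ that lie in a free ball containing $x_W$. It includes a point $a_W$ of $E$ nearest to $x_W$.

\begin{lem}\label{visible}
If $W$ is enclosed, then $E_W\subset B(x_W,6\rho\ell(W))$, and for every hyperplane some point of $E_W$ has distance at least $\ell(W)/(2\rho)$ from it. The family $\ell(W)^{n-m}\max_{E_W}|P_W|$, over enclosed $W$, is controlled on $Y$.
\end{lem}
\begin{proof}
Let $\ell=\ell(W)$. A free ball containing $x_W$ has radius less than $3\rho\ell$, since otherwise $W$ would be exposed. Given a hyperplane, choose its unit normal $\nu$ so that $(x-x_W)\cdot\nu\le0$ on it. As $t$ grows, the closure of $B(x_W+t\nu,t)$ first meets $E$ at a point $a$, for some $t<\rho\ell$. Then $a\in E_W$ and
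$$(a-x_W)\cdot\nu=|a-x_W|^2/(2t)\ge\ell/(2\rho).$$

Let $U_W$ be the union of $W$ and all free balls containing $x_W$. If such a ball contains a point of $E$, then it shares a ball of radius $\ell/4$ with $W$. So \eqref{sob} gives $\ell^{n-m}\max_{E_W}|P_W|\lesssim\int_{U_W}|\nabla^mF|$ for $F\in Y$. It remains to show that the sets $U_W$ have bounded overlap.

Let $z\in U_W\setminus W$, and let $B$ be a free ball containing $z$ and $x_W$. Its radius is at least $\ell/4$, and the midpoint of $[z,x_W]$ has distance at least $\ell/(96\rho)$ from $\partial B$. Thus $B$ contains a cone with vertex $z$, aperture $c=c(\rho)$ and length $c\ell$ around the direction of $x_W-z$. Suppose that also $z\in U_{W'}\setminus W'$ with $W'$ enclosed, and that the direction of $x_{W'}-z$ lies in this cone. If $\ell(W')/\ell$ were small enough, then $x_{W'}\in B$ and $W'$ would be exposed. So, after splitting the directions into boundedly many classes, the cubes in one class have comparable sides. Their number is therefore bounded.
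\end{proof}

\begin{lem}\label{enclosed}
There is $C_1=C_1(m,n)\ge C_0$ such that, for all $\rho$ and all $H'\ge C_1$, the enclosed cubes split into a pinned collection $\Z_0$ and a collection of \emph{open} cubes with the following properties. For each open $W$ there is a cube $W^+\subset C_1W$ larger than $W$. The differences $\|P_W-P_{W'}\|_W$, where $W$ is open, $W'\subset H'W$ and $\ell(W')\ge\ell(W)/H'$, are controlled.
\end{lem}
\begin{proof}
For an oriented line $\Lambda$ meeting $W$, let $I_W(\Lambda)$ be the segment of length $\sqrt nH'\ell(W)$ that starts where $\Lambda$ enters $W$. We shall choose $\eta>0$ small, and then $\delta_0,\dots,\delta_{m-1}\in(0,1/4)$ small in this order.

Let $\T_0$ be the collection of enclosed cubes. Suppose that $\T_k$ is defined and $W\in\T_k$. We say that $\Lambda$ is \emph{blocked} for $W$ if $I_W(\Lambda)$ meets a cube of $\T_k$ with side at most $\delta_k\ell(W)$. In that case let $G(\Lambda)$ be the first such cube, and let $I_W^k(\Lambda)$ be the part of $I_W(\Lambda)$ up to its first point $x(\Lambda)$ in $G(\Lambda)$. For unblocked lines put $I^k_W=I_W$. In both cases the length of $I_W^k$ is comparable to $\ell(W)$. Let $\T_{k+1}$ consist of those $W\in\T_k$ whose blocked lines have measure at least $\eta\ell(W)^{n-1}$.

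{\bf Step 1.} \emph{On each line, the interiors of the segments $I^k_W$, $W\in\T_k$, have bounded overlap.} Suppose that $z$ is interior to $I^k_{W_1}$ and $I^k_{W_2}$, with $\ell(W_1)/\ell(W_2)$ very small. Then $I_{W_1}$ is shorter than $\dist(W_1,W_2)$, so the line meets $W_2$, then $W_1$, and then $z$. But $I^k_{W_2}$ stops on reaching $W_1$ at the latest, which is a contradiction. Hence all the cubes in question have comparable sides, and the claim follows.

{\bf Step 2.} \emph{For $0\le k\le m$ and $W\in\T_k$ there are projections $\pi^k_W$ of $\PP$ onto $\PP_{k-1}$, uniformly bounded for $\|\cdot\|_W$, such that the family $\|\pi_W^kP_W\|_W$ is controlled on $Y$.} In particular, $\T_m$ is pinned.

For $k=0$ take $\pi^0_W=0$. Assume the claim for some $k<m$. Let $W\in\T_{k+1}$, and normalize so that $x_W=0$ and $\ell(W)=1$. Let $J_xP$ be the Taylor polynomial of degree $k-1$ of $P$ at $x$. Let $\sigma$ be the image under $x(\cdot)$ of the measure on the blocked lines. It has mass at least $\eta$, and $\sigma(B(x,r))\lesssim r^{n-1}$. We claim that
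\begin{equation}\label{cpt}
\|P\|_W\lesssim\int\|J_xP\|_W\,d\sigma(x)+\max_{E_W}|P|\qquad(P\in\PP_k),
\end{equation}
with a constant independent of $\delta_k$. If not, we pass to a weak limit of measures and a Hausdorff limit of sets. We find $0\ne P\in\PP_k$ that vanishes on a set contained in no hyperplane, by Lemma \ref{visible}. Moreover $J_xP=0$ on the support of a nonzero measure with the same growth bound. This is impossible for $k=0$. For $k\ge1$, the polynomial $P$ is homogeneous of degree $k$ about each point of the support. By Euler's identity it is invariant under translation by differences of such points, and these span a space of dimension at least $n-1$. So $P$ is a multiple of the $k$th power of an affine function, and its zero set is a hyperplane. This contradiction proves \eqref{cpt}.

Let $G=G(\Lambda)$ and $x=x(\Lambda)$. For $P\in\PP$, the polynomial $\pi^k_GP-J_xP=\pi^k_G(P-J_xP)$ has degree less than $k$ and is bounded by $C\ell(G)^k\|P\|_W$ on $G$. Therefore
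$$\|\pi^k_GP-J_xP\|_W\le C\delta_k\|P\|_W,$$
with $C$ independent of $\delta_k$. If $\delta_k$ is small, the seminorm
$$q(P)=\int_{\rm blocked}\|\pi^k_{G(\Lambda)}P\|_W\,d\Lambda+\max_{E_W}|P|$$
satisfies $q\lesssim\|\cdot\|_W$ on $\PP$ and $q\gtrsim\|\cdot\|_W$ on $\PP_k$. Lemma \ref{hb} gives a projection $\pi_W^{k+1}$ onto $\PP_k$ with $\|\pi^{k+1}_WP\|_W\lesssim q(P)$. Write $P_W=(P_W-P_G)+P_G$, use Lemma \ref{lines}(i) and \eqref{poly}, and undo the normalization. We obtain
$$\|\pi^{k+1}_WP_W\|_W\lesssim\int_{\rm blocked}\Big(\int_{I^k_W}g\,ds+\ell(G)^{1-n}\|\pi^k_GP_G\|_G\Big)d\Lambda+\ell(W)^{n-m}\max_{E_W}|P_W|.$$
By Step 1, a given cube $G$ equals $G(\Lambda)$ for boundedly many $W$ on each line. The lines meeting $G$ have measure $C\ell(G)^{n-1}$. So the three terms are controlled on $Y$ by Lemma \ref{lines}(ii), the induction hypothesis and Lemma \ref{visible}.

{\bf Step 3.} Let $W\in\T_k\setminus\T_{k+1}$ with $k<m$, and let $\ell=\ell(W)$. If $W'\subset H'W$ and $\ell(W')\ge\ell/H'$, then $I_W(\Lambda)$ meets $W'$ for a set of lines of measure at least $c\ell^{n-1}$. If $\eta\le c/2$, half of them are unblocked. By Step 1 and Lemma \ref{lines}, the differences $\|P_W-P_{W'}\|_W$ are controlled. We call $W$ open if $C_1W$ contains a Whitney cube larger than $W$. It remains to show that the other cubes $W$ of this step are pinned.

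Let $s=s(m,n)$ be large. Choose $C_1$ so that every Whitney cube meeting $sW$ lies in $C_1W$. All these cubes then have side at most $\ell$. Start from a cube containing a point $x\in\frac s2W\setminus E$, and apply $A\mapsto A^+$ as long as the cube is exposed. The sides grow geometrically and the cubes stay within distance $C(n)\ell$ of $x$. So we stop at an enclosed cube $G\subset sW$ with $x\in2C_0G$ and $|a_G-x|\le C(n)\ell$.

Let $P\in\PP$ with $\sup_{sW}|P|=1$. Then $|P|\ge c$ on a cube of side $cs\ell$ in $\frac s2W$, where $c=c(m,n)$. If $s$ is large, it follows that the enclosed cubes $G\subset sW$ with $|P(a_G)|\ge c$ have total volume $\gtrsim\ell^n$. The function
$$\Lambda\mapsto\ell^{-1}\sum_{G\subset sW\ \rm enclosed}\operatorname{length}(I_W(\Lambda)\cap G)\,|P(a_G)|$$
is bounded, and its integral is $\gtrsim\ell^{n-1}$. If $\eta$ is small, so is its integral over the unblocked lines. We apply this to a multiple of $P_W$, and compare $P_W$ with $P_G$ by Lemma \ref{lines}(i). This gives
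$$\|P_W\|_W\lesssim\int\!\!\int_{I_W^k}g\,ds\,d\Lambda+\sum_{G\subset sW\ \rm enclosed}\Big(\frac{\ell(G)}\ell\Big)^m\ell(G)^{n-m}|P_G(a_G)|.$$
For fixed $G$, the sum over $W$ of $(\ell(G)/\ell(W))^m$ is bounded. Hence the right side is controlled on $Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{geo}]
Put $t=2\sqrt nC_1^2+10$ and $C_2=3t$. Given $H$, take $H'=4H$, and take $\rho$ and $N\ge H$ large in terms of $H$. Two cubes are linked if a chain of length at most $N$ joins them, or if they form a pair as in Lemma \ref{enclosed}. Then (b) holds, and (c) holds for all $W\notin\Z_0$. Let $\Z_1\supset\Z_0$ consist of the cubes linked to a member of $\Z_0$. This collection is pinned.

Call $W,W'\notin\Z_1$ a \emph{bad pair} if they satisfy the other hypotheses of (d) for some $a$ and $r$, but not its conclusion. Fix $a$ and $r$ for each bad pair. It suffices to find a pinned collection that contains a member of every bad pair, and to add it to $\Z_1$.

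{\bf Step 1.} \emph{The shape of a bad pair.} Normalize so that $a=0$ and $r=1$. Neither cube is open, so both are exposed. For large $\rho$ and $N$, exposed cubes $A,A'\subset B(0,H)$ with sides at least $1$ have the following two properties.

First, $x_A\cdot\nu_A\ge-1$, because $0\notin B_A$. Second, if $|\nu_A+\nu_{A'}|\ge1/C_2$, then $A$ and $A'$ are linked. Indeed, for $z=2C_2^2(H+2)(\nu_A+\nu_{A'})$ we have $(z-x_A)\cdot\nu_A\ge2$, and likewise for $A'$. So $B(z,1)\subset B_A\cap B_{A'}$, and the segments from $x_A$ and $x_{A'}$ to $z$ stay at distance $\gtrsim1$ from $E$.

In particular $|\nu_W+\nu_{W'}|<1/30$. Let $x\in B(t\nu_W,1)\setminus E$. Start from a cube containing $x$ and apply $A\mapsto A^+$ until we have a cube $G$ that belongs to $\Z_0$ or has side at least $1$. Then $x\in2C_1G$. Either $G$ is the initial cube, so that $\diam G\le|x|$, or $\ell(G)\le C_1$. In both cases $|x-x_G|\le(t+1)/2$. Hence $G\subset B(0,C_2)$ and $x_G\cdot\nu_W>2$.

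Suppose that $G\notin\Z_0$. If $G$ is open, then it is linked to $W$. If $G$ is exposed, then $x_G\cdot(\nu_W+\nu_G)>1$, and again it is linked to $W$. Both are impossible for a bad pair, so $G\in\Z_0$. Writing $Z$ for the union of the cubes of $\Z_0$, we conclude that $Z\cap B(0,C_2)$ has volume $\gtrsim1$.

Consider the lines whose direction is within $1/30$ of $\nu_W$ and which meet $Z\cap B(0,C_2)$ in length at least $c$. For small $c$ they have measure $\gtrsim1$. Parametrize such a line by arc length from a point of $B(0,C_2)$. Let $J$ and $J'$ be the segments with parameters in $[10H,10H+1]$ and $[-10H-1,-10H]$. For large $\rho$, their unit neighborhoods lie in $B_W$ and $B_{W'}$, respectively. So the cubes meeting $J$ are linked to $W$, and those meeting $J'$ are linked to $W'$. In particular, $J$ and $J'$ miss $Z$.

{\bf Step 2.} \emph{Choosing a member.} We return to the original scale. Call the components of $\Lambda\setminus Z$ \emph{gaps}. The gaps that contain $J$ and $J'$ have length at least $r$, and their distance is comparable to $r$. On the line $\Lambda$, assign the bad pair to the shorter of these two gaps, breaking ties in favor of $J$.

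A gap $\Gamma$ receives boundedly many pairs. Indeed, the other gap $\Gamma'$ is at least as long as $\Gamma$, and $\dist(\Gamma,\Gamma')\lesssim\operatorname{length}(\Gamma)$. So there are boundedly many choices for $\Gamma'$, also when $\Gamma$ is unbounded. The two gaps determine $r$ up to a constant factor, and they determine the position of the pair up to distance $Cr$.

For at least half of its lines, a bad pair is assigned to the gap on the side of one and the same member, say $W$. On such a line let $I$ be the segment that starts with $J$ and ends at the endpoint of $\Gamma$ facing $\Gamma'$. This endpoint lies in a cube $G\in\Z_0$. Let $A$ be a cube meeting $J$. By Lemma \ref{lines}(i) and \eqref{poly},
$$\|P_W\|_W\lesssim\int\Big(r^{1-n}\|P_W-P_A\|_W+\int_Ig\,ds+\ell(G)^{1-n}\|P_G\|_G\Big)d\Lambda,$$
where we integrate over these lines. On each line the segments $I$ have bounded overlap, and each cube $G$ is adjacent to at most two gaps. Each cube belongs to boundedly many bad pairs. So the right side is controlled on $Y$, and the chosen members form a pinned collection.
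\end{proof}

\section{Proofs}\label{s-proofs}

\subsection{Proof of Theorem \ref{main}}

Let $\Omega$ be a ball with $E\subset\frac12\Omega$. Let $\|f\|_0$ be the trace norm computed with extensions that vanish outside $\Omega$. A cutoff and the Poincar\'e inequality give $\inf_{P\in\PP}\|f-P\|_0\lesssim\|f\|_{L^{m,1}(E)}$. By Lemma \ref{hb}, the subspace $\PP|_E$ is the range of a projection of norm at most $\dim\PP$. So there is a linear map $f\mapsto P(f)\in\PP$ with $\|f-P(f)\|_0\lesssim\|f\|_{L^{m,1}(E)}$. It therefore suffices to construct a linear extension operator with
\begin{equation}\label{goal}
\|\nabla^mTf\|_{L^1}\lesssim\|\nabla^mF\|_{L^1}
\end{equation}
for every extension $F$ of $f$ that vanishes outside $\Omega$. Below, $F$ is such an extension.

{\bf Partitions of unity.} Choose $k_0$ so that the Whitney cubes of side at least $2^{-k_0}$ miss $\Omega$. Choose $k_1>k_0$ so that $2^{-k_1}$ is much smaller than the distances between points of $E$. Let $\W'=\{A\in\W:\ell(A)\ge2^{-k_1}\}$, and let $\varphi_A$, $A\in\W$, be the Whitney partition of unity.

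The function $1-\sum_{A\in\W'}\varphi_A$ consists of one bump at each $a\in E$. Add this bump to $\varphi_{A_a}$, where $A_a\in\W'$ is a cube near $a$ with side $\approx2^{-k_1}$. Now the functions $\varphi_A$, $A\in\W'$, form a partition of unity on $\R^n$, with $|\nabla^j\varphi_A|\lesssim\ell(A)^{-j}$, and only $\varphi_{A_a}$ is nonzero at $a$. The sets $S_A=\{\varphi_A\ne0\}$ have bounded overlap. If $S_A$ meets $S_{A'}$, then a chain of length at most $C(n)$ joins $A$ and $A'$.

Let $\psi\in C^m(\R^n)$ be the tensor product cardinal B-spline with support $[0,m+2]^n$. A \emph{box of level $k$} is a cube $Q=2^{-k}(i+[0,m+2]^n)$ with $i\in\mathbb Z^n$, and we put $\psi_Q(x)=\psi(2^kx-i)$. The functions $\psi_Q$ of each level sum to $1$. The two-scale relation \cite[Chapter 4]{Ch} states that
\begin{equation}\label{refine}
\psi_Q=\sum_{Q'\subset Q}\mu(Q',Q)\psi_{Q'},\qquad\mu(Q',Q)\approx1,\qquad\sum_{Q\supset Q'}\mu(Q',Q)=1,
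\end{equation}
where $Q$ has level $k-1$ and $Q'$ has level $k$.

Call a box $Q$ of level $k$ \emph{active} if $\dist(Q,E)\le C_32^{-k}$. Say that $W\in\W$ is \emph{near} $Q$ if $\ell(W)\ge2^{-k}$ and $W$ lies in the $C_42^{-k}$-neighborhood of $Q$. We choose $C_3$ and $C_4\ge C_2+C_3+\sqrt nC_1$, depending only on $m$ and $n$, with this property: if $S_A$ meets $S_{A'}$ and $2^{-k}=\min(\ell(A),\ell(A'))$, then every box of level $k$ that meets $S_A$ is active, and $A$ and $A'$ are near it. Then we apply Proposition \ref{geo} with $H$ large in terms of $C_3$ and $C_4$.

{\bf Polynomials on pinned cubes.} Let $W\in\Z$. By Lemma \ref{hb}, the restriction of $P_W$ to $Y$ has a linear extension $\lambda_W$ to $L^{m,1}(\R^n)$ such that the family $\|\lambda_WF\|_W$ is controlled. The polynomial $G_W(f)=P_WF-\lambda_WF$ depends only on $f$, and it does so linearly. We add all cubes of side at least $2^{-k_0}$ to $\Z$, and put $G_W=0$ for these. Parts (b)--(d) of Proposition \ref{geo} remain true, and
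\begin{equation}\label{fit}
\sum_{W\in\Z}\|P_WF-G_W(f)\|_W\lesssim\|\nabla^mF\|_{L^1}.
\end{equation}

{\bf The tree.} Consider all sequences $\gamma=(Q_{k_0}\supset\dots\supset Q_k)$ of active boxes of consecutive levels, with $k\le k_1$. They form a finite forest in which $\gamma^-$ is obtained by deleting the last box. Let $\mu_\gamma$ be the product of the numbers $\mu(Q_{i+1},Q_i)$ along $\gamma$, and put
$$\psi_\gamma=\mu_\gamma\psi_{Q_k},\qquad\beta_\gamma=\mu_\gamma2^{k(m-n)}.$$
A box containing an active box is active. So by \eqref{refine}, the numbers $\mu_\gamma$ with a given last box sum to $1$.

Let $I(\gamma)$ be the set of cubes $W\notin\Z$ near $Q_k$. It has bounded cardinality, and it is empty for $k=k_0$. For $x\in V_\gamma=\PP^{I(\gamma)}$ put
$$p^j(x)=2^{-kj}\max_{W\in I(\gamma)}\sup_{Q_k}|\nabla^jx(W)|,\qquad|x|=\max_jp^j(x).$$
We use the convention $x(W)=G_W(f)$ for $W\in\Z$. For $W\in I(\gamma)$ let $\widehat W=W^+$ if $\ell(W)=2^{-k}$. In all other cases, including $W\in\Z$, let $\widehat W=W$. The choice of $C_4$ gives $\widehat W\in I(\gamma^-)\cup\Z$. So we may define $L^f_\gamma:V_{\gamma^-}\to V_\gamma$ by
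$$(L_\gamma^fx)(W)=x(\widehat W).$$
For $x\in V_\gamma$, let $\Theta_\gamma^fx$ be the list of the following objects, with the maximum norm:
\begin{itemize}
\item the polynomials $x(W)-x(W')$, normed as in $V_\gamma$, where $W\in I(\gamma)$ and $W'\in I(\gamma)\cup\Z$ are joined by at most two links;
\item the numbers $x(A_a)(a)-f(a)$, where $A_a\in I(\gamma)$.
\end{itemize}
For a family $x=(x_\gamma)$ put $h_\gamma=x_\gamma-L_\gamma^fx_{\gamma^-}$ and
$$\mathcal J(x,f)=\sum_\gamma\beta_\gamma\big(|h_\gamma|+|\Theta^f_\gamma x_\gamma|\big).$$

Give the edge $\gamma$ the map $L_\gamma^0$ and the seminorm $N_\gamma=\beta_\gamma|\Theta^0_{\gamma^-}\cdot|$. Attach to each $\gamma$ an extra leaf with seminorm $\beta_\gamma|\Theta_\gamma^0\cdot|$. Then cut the forest at all vertices with $I(\gamma)=\emptyset$, so that such a vertex is a leaf of the part above it and the root of the part below it. This gives finitely many systems of bounded dimension. Since $\beta_\gamma\approx\beta_{\gamma^-}$ and the branching is bounded, the total norm of a section $x$ is comparable to $\mathcal J(x,0)$.

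These systems are $K$-graded with $\epsilon_\gamma=0$ and $K=K(m,n)$. Inequality \eqref{G1} holds because $Q_k\subset Q_{k-1}$. For \eqref{G2}, suppose that $I(\gamma)\ne\emptyset$. Let $x\in V_{\gamma^-}$, and let $W\in I(\gamma^-)$ attain $p^j(x)$. Apply Proposition \ref{geo}(d) with $r=2^{-k}$, a point $a\in E$ nearest to $Q_k$, and any $W'\in I(\gamma)$. It shows that $W$ is linked to some $W''\in I(\gamma)\cup\Z$. So $x(W)$ differs from $P=x(\widehat{W''})$ by at most $N_\gamma(x)/\beta_\gamma$. Either $P=0$, or $P$ is a component of both $x$ and $L^0_\gamma x$. Now \eqref{G2} follows from
$$\sup_{Q_k}|\nabla^jP|\ge\sup_{Q_{k-1}}|\nabla^jP|-C2^{-k}\sup_{Q_{k-1}}|\nabla^{j+1}P|.$$

Let $S$ be the projection given by Theorem \ref{tree} on each of these systems. We have $\mathcal J(x,f)\approx\sum_w\|d_w(x_{w^-},x_w)-t_w(f)\|$, where $d_w$ and $t_w$ are linear and $\|d_w\cdot\|=e_w$. Project $t_w(f)$ onto the range of $d_w$ by Lemma \ref{hb}, and choose a preimage $z_w(f)$ linearly. Then $\|x-z(f)\|\lesssim\mathcal J(x,f)$ for every section $x$. The section $x^f=Sz(f)$ is linear in $f$, and $x^f-x=S(z(f)-x)$. Therefore
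\begin{equation}\label{nearmin}
\mathcal J(x^f,f)\lesssim\inf_x\mathcal J(x,f).
\end{equation}

{\bf Trace Part:} Test \eqref{nearmin} with $x_\gamma(W)=P_WF$ for $W\in I(\gamma)$. The terms of $\mathcal J$ then depend on $\gamma$ only through $\mu_\gamma$ and the last box. Each Whitney cube is near boundedly many boxes. By Proposition \ref{geo}(b), by \eqref{fit}, and by \eqref{sob} near each $a\in E$, we get
\begin{equation}\label{trace}
\mathcal J(x^f,f)\lesssim\|\nabla^mF\|_{L^1}.
\end{equation}

{\bf Extension Part:} From now on $x=x^f$. For $W\notin\Z$ put $u_{W,k}=\sum\psi_\gamma x_\gamma(W)$, summed over the sequences $\gamma$ of level $k$ with $W\in I(\gamma)$. For $W\in\Z$ put $u_{W,k}=G_W(f)$. Let $u_A=u_{A,k}$ where $2^{-k}=\ell(A)$, and define
$$F_1=\sum_{A\in\W'}\varphi_Au_A,\qquad Tf=F_1+\sum_{a\in E}\big(f(a)-F_1(a)\big)\varphi_{A_a}.$$
Then $T$ is linear and $Tf|_E=f$.

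Suppose that $W\notin\Z$, and that every box of level $k$ meeting a set $U$ is active and has $W$ near it. By \eqref{refine},
\begin{equation}\label{tele}
u_{W,k}-u_{\widehat W,k-1}=\sum_{\gamma\text{ of level }k}\psi_\gamma h_\gamma(W)\qquad\text{on }U.
\end{equation}
The same hypothesis then holds for $\widehat W$ and $k-1$, unless $\widehat W\in\Z$. We iterate \eqref{tele} until we reach $\Z$, which happens by level $k_0$. Thus on $S_A$ the function $u_A$ is a polynomial plus a sum of terms $\psi_\gamma h_\gamma(W)$, at most one for each $\gamma$. Since the sets $S_A$ have bounded overlap,
$$\sum_A\int_{S_A}|\nabla^mu_A|\lesssim\sum_\gamma\sum_{W\in I(\gamma)}\int|\nabla^m(\psi_\gamma h_\gamma(W))|\lesssim\sum_\gamma\beta_\gamma|h_\gamma|.$$

Next let $S_A$ meet $S_{A'}$, and let $2^{-k}=\min(\ell(A),\ell(A'))$. If one of the two cubes is not in $\Z$, then on $S_A\cap S_{A'}$ we have
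$$u_{A,k}-u_{A',k}=\sum_\gamma\psi_\gamma\big(x_\gamma(A)-x_\gamma(A')\big),$$
and these differences are entries of $\Theta_\gamma^fx_\gamma$. The functions $u_A$ and $u_{A'}$ differ from $u_{A,k}$ and $u_{A',k}$ by boundedly many sums \eqref{tele}. If both cubes are in $\Z$, then $u_A-u_{A'}=G_A(f)-G_{A'}(f)$, and we use \eqref{fit} and Proposition \ref{geo}(b). Altogether,
$$\sum_{A,A'}\sum_{j<m}\ell(A)^{j-m}\int_{S_A\cap S_{A'}}|\nabla^j(u_A-u_{A'})|\lesssim\mathcal J(x,f)+\|\nabla^mF\|_{L^1}.$$
The product rule, the identity $\sum\varphi_A=1$ and \eqref{trace} now give $\|\nabla^mF_1\|_{L^1}\lesssim\|\nabla^mF\|_{L^1}$.

Finally, $\|\nabla^m\varphi_{A_a}\|_{L^1}\lesssim\ell(A_a)^{n-m}$. If $A_a\notin\Z$, then
$$f(a)-F_1(a)=\sum_\gamma\psi_\gamma(a)\big(f(a)-x_\gamma(A_a)(a)\big),$$
so these corrections cost at most $C\mathcal J(x,f)$. If $A_a\in\Z$, we use \eqref{fit} and \eqref{sob} instead. This proves \eqref{goal}.

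{\bf The inhomogeneous space.} Let $Q_i$ be the unit lattice cubes. Take a smooth partition of unity $\theta_i$ with supports in $2Q_i$, and cutoffs $\chi_i$ that equal $1$ on $2Q_i$ and are supported in $3Q_i$. Let $\Xi_i\subset5Q_i\setminus3Q_i$ be translates of a fixed finite set on which no nonzero member of $\PP$ vanishes. Apply the homogeneous result to the data $\theta_if$ on $E\cap3Q_i$ and $0$ on $\Xi_i$, and call the extension $F_i$. Since $F_i=0$ on $\Xi_i$, every extension $F$ of $f$ satisfies
$$\|F_i\|_{W^{m,1}(5Q_i)}\lesssim\|\nabla^mF_i\|_{L^1}\lesssim\|\nabla^m(\theta_iF)\|_{L^1}.$$
So $f\mapsto\sum_i\chi_iF_i$ is the required operator. \qed

\subsection{Proof of Theorem \ref{bv}}

Let $E_k$ be increasing finite sets whose union $E_\infty$ is dense in $E$. Let $f\in BV^m|_E$ have norm $1$. By mollification, the $W^{m,1}$-trace norm of $f|_{E_k}$ is at most $1$. Let $F_k$ be its extension from Theorem \ref{main}. Along a fixed free ultrafilter, $F_k$ converges in $L^1_{\rm loc}$ to a function $F_\infty$, which is linear in $f$ and satisfies $\|F_\infty\|_{BV^m}\lesssim1$. The measures $|\nabla^mF_k|\,dx$ converge weakly$^*$ to a measure $\sigma$ of mass $\lesssim1$.

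Comparing the polynomials in \eqref{sob} on the balls $B(a,2^ir)$, we get for $r\le1$
$$\operatorname*{osc}_{B(a,r)}F_k\lesssim r+\sum_{i\ge0,\ 2^ir\le1}2^{-i}(2^ir)^{m-n}\int_{B(a,2^ir)}|\nabla^mF_k|.$$
For $a\in E_\infty$ and large $k$, this bounds the difference between $f(a)$ and the mean of $F_k$ on $B(a,r)$. Pass to the limit in $k$, and then let $r\to0$. The continuous function $h=f-F_\infty|_E$ satisfies $h(a)=0$ if $m>n$, and $|h(a)|\lesssim\sigma(\{a\})$ if $m=n$.

If $m>n$, we are done. If $m=n$, then $\sum_{E_\infty}|h(a)|\lesssim1$, and so $h$ vanishes at every non-isolated point of $E$. The isolated points belong to $E_\infty$. For each of them fix a smooth bump $\phi_a$ with $\phi_a(a)=1$ and $\phi_a=0$ on $E\setminus\{a\}$. By scaling we may take $\|\phi_a\|_{W^{n,1}}\lesssim1$. Then $F_\infty+\sum_ah(a)\phi_a$ is the required extension. \qed

\subsection{Proof of Theorem \ref{tree}}

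Fix a system of dimension at most $D$, where $D\ge1$. For an edge $w$ define a seminorm on $V_{w^-}$ by
$$c_w(P)=\min\Big\{\sum_{u\ge w}e_u(y):y\text{ is a section with }y_{w^-}=P\Big\}.$$
We write $c_w(y)=c_w(y_{w^-})$, and call the minimizers \emph{optimal at $w$}. Take $v_i$ and $\xi_i$ as in \eqref{auer} for $q=c_w$, and optimal sections $y^i$ with $y^i_{w^-}=v_i$. On the kernel of $c_w$, optimal sections can be chosen linearly. Adding these to $\sum\xi_i(P)y^i$, we obtain a linear map $U_w$ from $V_{w^-}$ to sections with
\begin{equation}\label{lift}
(U_wP)_{w^-}=P,\qquad e_u(U_wP)\le\kappa_{w,u}c_w(P)\quad(u\ge w),\qquad\sum_{u\ge w}\kappa_{w,u}\le D.
\end{equation}

A \emph{region at $w$} is a set $R$ of edges $u\ge w$ that contains, with each $u$, all edges from $w$ to $u$. Let $\partial R$ be the set of minimal edges of $\{u\ge w\}\setminus R$. Put
$$\En_R(y)=\sum_{u\in R}e_u(y),\qquad\Bd_R(y)=\sum_{u\in\partial R}c_u(y).$$
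Thus $\Bd_\emptyset=c_w$. For regions $R\subset R'$ at $w$ we have
\begin{equation}\label{dp}
\Bd_R(y)\le\En_{R'\setminus R}(y)+\Bd_{R'}(y),
\end{equation}
with equality if $y$ is optimal at $w$.

A nonempty region defines a system with root $w^-$ and edges $R\cup\partial R$. We replace the spaces at $w^-$ and on $\partial R$ by $0$, and we put $N_u=c_u$ for $u\in\partial R$. We call $R$ \emph{$M$-solvable} if this system is $M$-solvable. The system of a region is $K$-graded if the original system is. A subregion of $R$ has the same system whether we form it from the original system or from that of $R$. A single edge is $D$-solvable by Lemma \ref{hb}.

\begin{lem}\label{glue}
Suppose that the edges are partitioned into $M$-solvable regions $R_w$ at the edges $w\in\T$. For $w\in\T$, let $h_w$ be a linear combination of the $e_u$ with nonnegative coefficients such that $c_w(y)\le h_w(y)$ for all sections $y$. Assume one of the following:
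\begin{enumerate}
\item[\rm(a)] $\Bd_{R_w}(U_wP)\le\frac12c_w(P)$ for all $w\in\T$ and all $P$;
\item[\rm(b)] every path meets at most $N$ of the regions.
\end{enumerate}
Then there is a linear projection $S$ onto the sections with $\|Sz\|\le C\big(\|z\|+\sum_{w\in\T}h_w(z)\big)$. Here $C$ depends only on $M$ and $D$, and on $N$ in case {\rm(b)}.
\end{lem}
\begin{proof}
For a section $y$, let $y^w$ be the section of the system of $R_w$ that equals $y-U_wy_{w^-}$ on $R_w$. By \eqref{lift}, its energy on an edge $u\in R_w$ is at most $e_u(y)+\kappa_{w,u}h_w(y)$. Its energy on an edge $u\in\partial R_w\subset\T$ is at most $h_u(y)+h_w(y)\sum_{v\ge u}\kappa_{w,v}$.

Extend the map $y\mapsto y^w$ to all data, edge by edge, using Lemma \ref{hb}. Then apply the projection of $R_w$. We obtain sections $z^w$ of the systems of the regions, linear in $z$, which agree with $y^w$ when $z=y$ and satisfy
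$$\sum_w\|z^w\|\lesssim\|z\|+\sum_wh_w(z).$$
Define $x=Sz$ from the root downwards by $x=z^w+U_wx_{w^-}$ on $R_w$. Then $Sy=y$ for sections, and
$$\En_{R_w}(x)\le\|z^w\|+Dc_w(x),\qquad\Bd_{R_w}(x)\le\|z^w\|+\Bd_{R_w}(U_wx_{w^-}).$$
Each $u\in\T$ either starts at the root, so that $c_u=0$, or belongs to exactly one $\partial R_w$. In case (a), summing the second inequality gives $\sum_\T c_w(x)\le2\sum\|z^w\|$. In case (b), its last term is at most $Dc_w(x)$, and $N$ iterations give $\sum_\T c_w(x)\lesssim\sum\|z^w\|$. Summing the first inequality completes the proof.
\end{proof}

In case (b) we may take $h_w=\sum_{u\ge w}e_u$. So a system or a region that is a disjoint union of $M$-solvable regions, at most $N$ on each path, is $C(M,N,D)$-solvable. We refer to this as \emph{stacking}. The next lemma removes the bound on $N$. Its point is that the region may depend on the section.

\begin{lem}\label{random}
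Let $\theta=1/(2D)$ and $A\ge1$. Suppose that for every edge $w$ and every section $y$ there is an $M$-solvable region $R$ at $w$ with
\begin{equation}\label{gain}
c_w(y)\le A\,\En_R(y)+\theta\,\Bd_R(y).
\end{equation}
Then the system is $C(M,A,D)$-solvable.
\end{lem}
\begin{proof}
By \eqref{dp}, inequality \eqref{gain} persists when $R$ is enlarged. If $y$ is optimal at $w$, then $c_w(y)=\En_R(y)+\Bd_R(y)$, and \eqref{gain} gives $\Bd_R(y)\le\frac{2A}{2A+1}c_w(y)$. Such a section is also optimal at every $u\ge w$.

Start from any $M$-solvable region at $w$. By attaching a bounded number of layers of $M$-solvable regions for each $y^i$, we can achieve $\Bd_R(y^i)\le1/(2D)$ for all $i$. Then
\begin{equation}\label{decay}
\Bd_R(U_wP)\le\tfrac12c_w(P)\qquad(P\in V_{w^-}).
\end{equation}
By stacking, the enlarged region is $M'$-solvable with $M'=M'(M,A,D)$. Let $\mathcal R_w$ be the finite family of nonempty $M'$-solvable regions at $w$ that satisfy \eqref{decay}. We have shown that each $y$ satisfies \eqref{gain} for some $R\in\mathcal R_w$.

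On the convex set $\{y:\xi_i(y_{w^-})=1\}$, the maximum of the convex functions $A\En_R+\theta\Bd_R$, $R\in\mathcal R_w$, is at least $1$. By the separation theorem, some convex combination of them is at least $1$ on the whole set. Average these combinations over $i$, and recall that $c_w\le\sum|\xi_i|$. We obtain a probability measure on $\mathcal R_w$, with expectation $\mathbb E_w$, such that
$$c_w(y)\le\mathbb E_w\big[DA\,\En_R(y)+\tfrac12\Bd_R(y)\big]\qquad\text{for all sections }y.$$
Define, from the leaves upwards,
$$h_w=\mathbb E_w\Big[DA\,\En_R+\frac12\sum_{u\in\partial R}h_u\Big].$$
Then $c_w\le h_w$ on sections.

Now build a random partition. Choose a region at each edge that starts at the root, then at each boundary edge of these regions, and so on, independently and with the above laws. Let $\T$ be the set of edges at which a choice is made. For every datum $z$,
$$\mathbb E\sum_{w\in\T}h_w(z)\le DA\|z\|+\frac12\,\mathbb E\sum_{w\in\T}h_w(z).$$
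So the left side is at most $2DA\|z\|$. The expectation of the projections from Lemma \ref{glue}(a) is the required projection.
\end{proof}

Solvable regions will come from the next lemma, in which we divide by one section to lower the dimension. For $v\in R$ write $R_{\ge v}=\{u\in R:u\ge v\}$.

\begin{lem}\label{reduce}
Assume Theorem \ref{tree} for dimension $D-1$. Let $R$ be a nonempty region without leaves in a $K$-graded system of dimension at most $D$. Suppose that there are a section $y$, an index $j$ and numbers $\alpha_v=\alpha2^{-j|v|}>0$ such that
\begin{enumerate}
\item[\rm(i)] $\alpha_v\le p^j(y_v)\le|y_v|\le A\alpha_v$ for $v\in R$;
\item[\rm(ii)] $\sum e_v(y)/(\beta_v\alpha_v)\le A$ along every path in $R$;
\item[\rm(iii)] $\En_{R_{\ge v}}(y)+\Bd_{R_{\ge v}}(y)\le A\beta_v\alpha_v$ for $v\in R$.
\end{enumerate}
Then $R$ is $C(m,D,K,A)$-solvable.
\end{lem}
\begin{proof}
Put $r_v=e_v(y)$ and $k_v=y_v-L_vy_{v^-}$ for $v\in R$, and put $r_v=c_v(y)$ for $v\in\partial R$. From now on we work in the system of $R$. All vectors, functionals and coefficients are zero at its root and leaves. For a datum $z$ put $\lambda_v(z)=\sum_{u\le v}e_u(z)/(\beta_u\alpha_u)$. By \eqref{G1} and (iii), sections $x$ and data $z$ satisfy
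\begin{equation}\label{carl}
p^j(x_v)\lesssim\alpha_v\lambda_v(x),\qquad\sum_vr_v\lambda_{v^-}(z)\le A\|z\|.
\end{equation}

{\bf Step 1.} \emph{The reduced system.} For $v\in R$ choose a functional $\zeta_v$ with $\zeta_v(y_v)=1$ and $|\zeta_v|\le p^j/\alpha_v$. Put
$$V'_v=\ker\zeta_v,\quad\pi_vP=P-\zeta_v(P)y_v,\quad L'_v=\pi_vL_v,\quad N'_v(P)=N_v(P)+r_vp^j(P)/\alpha_v.$$
Let $\gamma_v^i=2A$ for $i\le j$, and $\gamma^i_v=2p^i(y_v)/\alpha_v$ for $i>j$. Define
$$\Phi^i_v=p^i+\gamma_v^ip^j,\qquad q^i(P)=\inf_{t\in\R}\Phi^i_v(P-ty_v).$$
Since $\gamma^i_v\alpha_v\ge2p^i(y_v)$, we have
$$\Phi^i_v(P-ty_v)\ge\Phi_v^i(P)+\gamma_v^i\big(|t|\alpha_v/2-2p^j(P)\big).$$
So the infimum is attained with $|t|\le4p^j(P)/\alpha_v$. For $P\in V'_v$ we have $p^j(P-ty_v)\ge|t|\alpha_v$, and hence
\begin{equation}\label{pq}
p^i\le q^i\le p^i+\gamma^i_vp^j\qquad\text{on }V'_v.
\end{equation}
Thus $\max_iq^i$ is an equivalent norm on $V_v'$. For $i>j$ and $v,v^-\in R$, inequality \eqref{G1} gives
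\begin{equation}\label{gam}
\gamma_v^i\le2^{j-i}(1+\epsilon_v)\gamma^i_{v^-}+Cr_v/(\beta_v\alpha_v).
\end{equation}
By (ii), the numbers $\epsilon'_v=C\big(\epsilon_v+\sum_{i>j}(\gamma_v^i+\gamma^i_{v^-})\big)$ have bounded sums along paths. We claim that the reduced system is graded by the seminorms $q^i$, with these numbers.

Let $v,v^-\in R$ and $P\in V'_{v^-}$. Put $\Delta=N'_v(P)/\beta_v$ and $P_t=P-ty_{v^-}$, so that
$$L_vP-ty_v=L_vP_t-tk_v.$$
The minimizing values of $t$ for $q^i(P)$ and for $q^i(L_vP)=q^i(L'_vP)$ satisfy $|t|\alpha_v\lesssim p^j(P)+\Delta$. For such $t$, condition (ii) gives
\begin{equation}\label{paid}
|tk_v|+N_v(P_t)/\beta_v+r_vp^j(P_t)/(\beta_v\alpha_v)\lesssim\Delta.
\end{equation}
Take $t$ minimizing for $q^i(P)$. By \eqref{G1}, \eqref{gam} and \eqref{paid},
$$q^i(L'_vP)\le\Phi_v^i(L_vP_t)+C\Delta\le2^{-i}(1+\epsilon_v)^2\Phi^i_{v^-}(P_t)+C\Delta.$$
This is \eqref{G1} for the reduced system.

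For \eqref{G2} with $i\ne j$, we use \eqref{pq} to get
$$q^i(L'_vP)\ge p^i(L_vP)-\gamma^i_vp^j(L_vP),\qquad p^i(P)\ge q^i(P)-\gamma_{v^-}^ip^j(P).$$
So the original inequality \eqref{G2} acquires the additional error $C(\gamma_v^i+\gamma^i_{v^-})p^j(P)+C\Delta$. Its first term is at most $Cq^{>i}(P)$ if $i<j$, and at most $\epsilon'_v|P|$ if $i>j$.

For $i=j$ take $t$ minimizing for $q^j(L_vP)$. Since $\Phi^j=(1+2A)p^j$, inequalities \eqref{G2} and \eqref{paid} give
$$q^j(L'_vP)\ge2^{-j}q^j(P)-Cp^{>j}(P_t)-C\epsilon_v|P_t|-C\Delta.$$
Here $|P_t|\lesssim|P|+\Delta$ and $p^{>j}(P_t)\le p^{>j}(P)+C(|P|+\Delta)\sum_{i>j}\gamma^i_{v^-}$. This proves the claim. By assumption, the reduced system has a bounded projection $S'$. We mark its energies with primes.

{\bf Step 2.} \emph{Passing between the two systems.} Write a section as $x_v=x'_v+s_vy_v$, where $x'_v=\pi_vx_v$ and $s_v=\zeta_v(x_v)$. Then
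$$x'_v-L'_vx'_{v^-}=\pi_v(x_v-L_vx_{v^-}-s_{v^-}k_v).$$
So \eqref{carl} gives $e'_v(x')\lesssim e_v(x)+r_v\lambda_{v^-}(x)$. By Lemma \ref{hb} on each edge and by \eqref{carl}, the map $x\mapsto x'$ extends to a bounded linear map $\Pi$ from data to reduced data.

Conversely, given a reduced section $x'$, define $x=Jx'$ by $s_v=s_{v^-}+\zeta_v(L_vx'_{v^-})$. Then
$$x_v-L_vx_{v^-}=x'_v-L'_vx'_{v^-}+s_{v^-}k_v,$$
and so $e_v(x)\lesssim e'_v(x')+|s_{v^-}|r_v$. By \eqref{carl},
$$|s_v|\lesssim\lambda'_v(x')+\sum_{u\le v}|s_{u^-}|\frac{r_u}{\beta_u\alpha_u}.$$
Gronwall's inequality and (ii) give $|s_v|\lesssim\lambda'_v(x')$. Then (iii) gives $\|Jx'\|\lesssim\|x'\|'$.

{\bf Step 3.} \emph{Multiples of $y$.} For a datum with $z_v=(P,P')$ define
$$\sigma_v=\sigma_{v^-}\big(1-\zeta_v(k_v)\big)+\zeta_v(P'-L_vP),\qquad(S_0z)_v=\sigma_vy_v\qquad(v\in R).$$
By (ii) we have $|\sigma_v|\lesssim\lambda_v(z)$. Also $e_v(S_0z)\lesssim e_v(z)+|\sigma_{v^-}|r_v$, so $S_0$ is bounded by \eqref{carl}. It fixes every section of the form $(s_vy_v)$.

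Put $S_1=JS'\Pi$. For a section $x$, the section $x-S_1x$ has that form. Hence $S=S_1+S_0(\mathrm{Id}-S_1)$ is a bounded projection onto the sections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
We use induction on $D$, the case $D=0$ being trivial.

{\bf Step 1.} \emph{Normalizations.} Replace $p^j$ by $b^jp^j$, where $b=2^{m+5}K$. This changes the norms by a bounded factor. After enlarging $K$ and the $\epsilon_w$, the coefficient of $p^{>j}$ in \eqref{G2} can be taken to be $2^{-m-5}$.

Let $\delta=\delta(m,K)>0$ be small. Make each edge with $\epsilon_w>\delta/2$ a region by itself. Group the other edges into maximal regions on which the integer part of $(2/\delta)\sum_{u\le w}\epsilon_u$ is constant. Each path meets boundedly many regions. By stacking, we may assume that $\sum\epsilon_w\le\delta$ along every path.

We now verify the hypothesis of Lemma \ref{random}. Fix $w$ and $y$. If $y_{w^-}=0$, take $R=\{w\}$. Otherwise, call $j$ an \emph{order} of a vector $P\ne0$ if $|P|\le2p^j(P)$. We construct the region by induction on an order $j$ of $y_{w^-}$. Extending by zero and using \eqref{G1}, we note that
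\begin{equation}\label{cut}
c_u(y)\le C_*\big(\beta_u|y_{u^-}|+e_u(y)\big),\qquad C_*=K+1.
\end{equation}

{\bf Step 2.} \emph{Following $y$ while it keeps its order.} Put $d_u=e_u(y)/(\beta_u|y_{u^-}|)$. Let $G$ be the region of those $u\ge w$ that are not leaves, for which $j$ is an order of $y_{v^-}$ whenever $w\le v\le u$, and for which $\sum_{w\le v\le u}d_v\le\delta$.

Put $\tau_v=p^{>j}(y_v)/p^j(y_v)$. For $v\in G$ we have $\tau_{v^-}\le2$. If $\delta$ is small, then \eqref{G1} and \eqref{G2} give
$$\Big|\frac{2^jp^j(y_v)}{p^j(y_{v^-})}-1\Big|\le\frac{\tau_{v^-}}{32}+C(\epsilon_v+d_v),\qquad\tau_v\le\frac34\tau_{v^-}+C(\epsilon_v+d_v)\le2.$$
So $\sum\tau_v\lesssim1$ along paths in $G$, and
\begin{equation}\label{straight}
|y_v|\approx p^j(y_v)\approx2^{-j(|v|-|w|)}|y_{w^-}|\qquad(v\in G).
\end{equation}
Each $u\in\partial G$ is of one of three kinds:
\begin{enumerate}
\item[(1)] $u$ is a leaf, or $d_u>\delta/2$;
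\item[(2)] $\sum_{w\le v<u}d_v>\delta/2$;
\item[(3)] $y_{u^-}$ has an order smaller than $j$.
\end{enumerate}
Indeed, if $j$ is not an order of $y_{u^-}$, then $\tau_{u^-}\le2$ shows that the largest of the numbers $p^i(y_{u^-})$ has $i<j$.

{\bf Step 3.} \emph{Marking.} Let $A=C_*/\theta$. Working upwards in $G$, put
$$s_u=e_u(y)+\sum_{v^-=u}s'_v,$$
where $s'_v=s_v$ if $v$ is an unmarked edge of $G$, and $s'_v=c_v(y)$ otherwise. Mark $u$ if $s_u>A\beta_u|y_{u^-}|$.

For any edge $u$, let $R(u)$ be the largest region at $u$ that consists of unmarked edges of $G$. Then $\En_{R(u)}(y)+\Bd_{R(u)}(y)=s'_u$. By \eqref{straight} and the marking rule, Lemma \ref{reduce} applies to every nonempty $R(u)$. So these regions are solvable with a uniform constant.

{\bf Step 4.} \emph{The region.} We start from the inequality
$$c_w(y)\le\En_{R(w)}(y)+\sum_{u\in\partial R(w)}c_u(y).$$
Each $u\in\partial R(w)$ is marked or belongs to $\partial G$. We attach a region at $u$ as follows.

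If $u$ is marked, attach $R'=\{u\}\cup\bigcup_{v^-=u}R(v)$. Since $\En_{R'}(y)+\Bd_{R'}(y)=s_u$, inequality \eqref{cut} gives
$$c_u(y)\le C_*e_u(y)+\theta s_u\le(C_*+1)\En_{R'}(y)+\theta\Bd_{R'}(y).$$
If $u$ is of kind (1), attach $\{u\}$. Then $c_u(y)\lesssim e_u(y)$, trivially for a leaf and by \eqref{cut} otherwise. At the edges of kind (2) attach nothing. They satisfy
$$\frac\delta2\sum_{u\text{ of kind (2)}}c_u(y)\le\sum_{v\in R(w)}d_vs_v\le A\,\En_{R(w)}(y).$$
If $u$ is of kind (3), attach the region that satisfies \eqref{gain} at $u$, given by the induction on the order. This kind does not occur for $j=0$.

Adding these estimates, we see that the resulting region $R$ satisfies \eqref{gain} with a constant depending only on $m$, $D$ and $K$. It is a disjoint union of uniformly solvable regions, at most $j+3$ on each path. By stacking it is uniformly solvable, and Lemma \ref{random} completes the proof.
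\end{proof}

\end{document}
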